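\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal{F}}
\newcommand{\calp}{\mathcal{P}}
\newcommand{\cala}{\mathcal{A}}
\newcommand{\calh}{\mathcal{H}}
\newcommand{\cali}{\mathcal{I}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\calx}{\mathcal{X}}
\newcommand{\caly}{\mathcal{Y}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\SL}{\textit{SL}}
\newcommand{\GL}{\textit{GL}}
\newcommand{\Sp}{\textit{Sp}}
\newcommand{\gen}[1]{\langle{#1}\rangle}
\newcommand{\nsg}{\trianglelefteq}
\newcommand{\sm}{\smallsetminus}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}\ }
\newenvironment{enuma}{\begin{enumerate}[{\rm(a) }]}{\end{enumerate}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
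\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Defi}[Thm]{Definition}
\newtheorem{Th}{Theorem}
\renewcommand{\theTh}{\Alph{Th}}

\title{Parabolic subsystems of simple fusion systems over $2$-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a simple fusion system over a finite $2$-group $S$, all of whose parabolic subsystems lie in one proper saturated subsystem, is the fusion system of $J_3$ or of a group of Lie type in odd characteristic. Nothing is assumed about the order or rank of $S$, or about the structure of the local subsystems. In particular, every exotic simple $2$-fusion system has at least two maximal parabolic subsystems. This is false at odd primes.
\end{abstract}

\maketitle

A saturated fusion system $\F$ over a finite $p$-group $S$ is \emph{exotic} if it is not the fusion system of a finite group. For odd $p$, many simple exotic systems are known. For $p=2$, the only known ones are the Benson--Solomon systems \cite{LO}, and Solomon's conjecture says that there are no others. The conjecture has been verified when $S$ is small in various senses: of order at most $2^9$ by Andersen, Oliver, and Ventura \cite{AOV}, of order $2^{10}$ \cite{BGLB}, of sectional rank at most $4$ \cite{O2}, or of class two \cite{vB}. Here we prove it for a class of systems defined by a condition on fusion, with no restriction on $S$.

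A \emph{parabolic subsystem} of $\F$ is one of the form $N_\F(U)$ with $1\ne U\nsg S$. At odd primes, exotic systems often come from automorphisms of small non-normal subgroups which lie in no parabolic subsystem. For example, in some of the simple exotic systems of \cite{O1}, every parabolic subsystem lies in $N_\F(S)$. We show that nothing of this kind happens at the prime $2$.

For $p=2$, let $\calp(\F)$ be the following set of parabolic subsystems:
\[ C_\F(z)\ \text{ for involutions $z\in Z(S)$}, \qquad
N_\F(U)\ \text{ for $U\nsg S$ with $C_S(U)\le U$}. \]
We say that $\calp(\F)$ \emph{spans} $\F$ if no proper saturated subsystem of $\F$ contains all of its members.

\begin{Th}\label{ThA}
Let $\F$ be a simple fusion system over a finite $2$-group. Then either $\calp(\F)$ spans $\F$, or $\F$ is the fusion system of $J_3$ or of a finite simple group of Lie type in odd characteristic.
\end{Th}

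\begin{proof}
If $\calp(\F)$ does not span, Proposition \ref{p:twin} produces a ``twin block'' over a field of order $q=2^n$. Apply Theorem \ref{t:big} if $q\ge4$, and Theorem \ref{t:two} if $q=2$.
\end{proof}

Without simplicity, we still obtain a description of $S$.

\begin{Th}\label{ThB}
Let $\F$ be a saturated fusion system over a finite $2$-group $S$ which is not spanned by $\calp(\F)$. Then $S$ has a normal subgroup $X=\Delta_1\times\dots\times\Delta_k$, with factors permuted transitively by $S$, such that $C_S(X)$ is elementary abelian. The factors are dihedral, or are Sylow $2$-subgroups of $\SL_3(2^n)$ or $\Sp_4(2^n)$.
\end{Th}

\begin{proof}
Combine Proposition \ref{p:closure} with Lemmas \ref{l:N} and \ref{l:Delta}(b).
\end{proof}

Theorem \ref{ThA} reduces Solomon's conjecture to systems in which the parabolic subsystems have no common normal subgroup. This is the setting of the amalgam method.

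\begin{Th}\label{ThC}
Let $\F$ be an exotic simple fusion system over a finite $2$-group $S$. Then no nontrivial subgroup of $S$ is normal in all members of $\calp(\F)$, and $\F$ has at least two maximal parabolic subsystems. If $C_\F(z)$ is constrained for each involution $z\in Z(S)$, then $\F$ is spanned by the fusion systems of finite groups $G_1,\dots,G_m$ with Sylow $2$-subgroup $S$, such that $C_{G_i}(O_2(G_i))\le O_2(G_i)$ and no nontrivial subgroup of $S$ is normal in every $G_i$.
\end{Th}

\begin{proof}
For $1\ne U\nsg S$, the subsystem $N_\F(U)$ is saturated and proper, so by Theorem \ref{ThA} it does not contain all of $\calp(\F)$. For the last statement, take models for the members of $\calp(\F)$.
\end{proof}

The closest earlier results are those of Aschbacher \cite{A2} and Henke \cite{He}. Aschbacher treated systems of characteristic $2$-type whose automizers have known composition factors. (In that setting, he obtained generation in the stronger sense of composing restrictions.) Henke used the condition adopted here, and treated systems all of whose local subsystems are solvable. In both papers, no local subsystem has a component. Once components are allowed, $k$ is unbounded, and so is the Lie rank of the examples. For instance, in $\Omega_{2^a+1}(r)$ with $a\ge2$ and $r\equiv\pm1\pmod 8$, each parabolic subsystem centralizes the involution in $Z(S)$. We do not determine exactly which systems of Lie type fail to be spanned.

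Our starting point, Proposition \ref{p:twin}, is modelled on Henke's Thompson-restricted subgroups, and uses the blocks and pushing up arguments of \cite{Ba,Ni,A1}. The dihedral groups attached to blocks are similar to those attached to pairs of essential subgroups in \cite{O2}. Most of the work lies in passing from a block to the whole of $\F$. We determine how the involutions of a block are fused. This leads either to a normal subsystem, which forces $k=1$, or to a quaternion fusion packet, to which Aschbacher's classification \cite{A3} applies.

Section \ref{s:back} collects what we need about fusion systems. Twin blocks are constructed in Section \ref{s:twin}, and the criterion for $k=1$ is proved in Section \ref{s:one}. The case $q\ge4$ is handled in Section \ref{s:big}, and the case $q=2$ in Sections \ref{s:inv}--\ref{s:quat}. The results quoted from group theory are stated in an appendix.

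Maps act on the right, $x^g=g^{-1}xg$, and $c_g$ is conjugation by $g$. We write $P^\#=P\sm\{1\}$. For a $2$-group $P$, let $\cala(P)$ be the set of elementary abelian subgroups of maximal order, and set
\[ J(P)=\gen{\cala(P)},\quad B(P)=C_P(\Omega_1Z(J(P))),\quad
j(P)=(\rk(P),|J(P)|,|B(P)|). \]
Triples are ordered lexicographically. If $P\le P^*$, then $j(P)\le j(P^*)$, with equality exactly when $B(P)=B(P^*)$. A \emph{transvection} of an elementary abelian $2$-group $E$ is an automorphism $\tau$ whose \emph{axis} $C_E(\tau)$ has index $2$; its \emph{center} is the generator of $[E,\tau]$.

\section{Background results about fusion systems}\label{s:back}

Throughout this section, $\F$ is a saturated fusion system over a finite $2$-group $S$. We refer to \cite{AKO} for definitions, and use Alperin's fusion theorem and the extension axiom freely. If $P$ is fully normalized and $P^*\in P^\F$, then some morphism defined on $N_S(P^*)$ sends $P^*$ to $P$. If $P$ is also $\F$-centric, then $N_\F(P)$ has a \emph{model}: a finite group $H$ which realizes it, with $P\nsg H$ and $C_H(P)\le P$. We also often use the fact that if $P\le S$ normalizes $U\le S$ and $U\nleq P$, then $N_U(P)\nleq P$.

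\begin{Lem}\label{l:closed}
Let $\F_0\subseteq\F$ be a saturated subsystem over $S$. If $\varphi\in\Hom_\F(P,S)$ and $\varphi|_Q$ lies in $\F_0$ for some $\F$-centric $Q\le P$, then $\varphi$ lies in $\F_0$.
\end{Lem}

\begin{proof}
By induction we can assume $Q\nsg P$. By the extension axiom, $\varphi|_Q$ extends to some $\psi\in\Hom_{\F_0}(P,S)$. Then $\varphi=c_z\psi$ for some $z\in Z(Q)$ by \cite[Proposition A.8]{BLO}.
\end{proof}

\begin{Lem}\label{l:ess}
Let $E$ be $\F$-essential, and let $x\in N_S(E)\sm E$. Then $x$ acts nontrivially on $E/\Phi(E)$, and on some factor of each $\Aut_\F(E)$-invariant series of $E$. If $x$ acts on $E/\Phi(E)$ as a transvection, then $|N_S(E):E|=2$.
\end{Lem}

\begin{proof}
The first statement holds since $E$ is centric and $O_2(\Out_\F(E))=1$. For the second, see \cite[Proposition 1.6(b)]{AOV}.
\end{proof}

\begin{Thm}[{\cite[Theorem I.3.10]{AKO}}]\label{t:sat}
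Let $\F_1$ be a fusion system over $S$, and let $\calh$ be a set of subgroups closed under $\F_1$-conjugacy, such that $\F_1$ is $\calh$-generated and $\calh$-saturated. If $\Out_S(P)\cap O_2(\Out_{\F_1}(P))\ne1$ for each $\F_1$-centric $P\notin\calh$, then $\F_1$ is saturated.
\end{Thm}

\begin{Lem}\label{l:normal}
Let $\calh$ be a set of subgroups of $S$ which is closed under $\F$-conjugacy and overgroups, and contains all $\F$-centric $\F$-radical subgroups. Assume that each $\F$-morphism $\varphi$ between members of $\calh$ is assigned an element $\pi(\varphi)$ of a fixed group, compatibly with composition and restriction. Then $\F$ has a normal subsystem over $\{s\in S\mid\pi(c_s)=1\}$.
\end{Lem}

\begin{proof}
By \cite{Ch}, $\F$ has a linking locality whose objects are the $\F$-centric members of $\calh$. On it, $\pi$ defines a homomorphism of partial groups. The kernel is a partial normal subgroup, and corresponds by \cite[Theorem A]{CH} to a normal subsystem over its intersection with $S$.
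\end{proof}

\begin{Defi}
A \emph{quaternion fusion packet} in $\F$ is an $\F$-invariant set $\Omega$ of subgroups of $S$ with the following properties, for all $L,L'\in\Omega$.
\begin{enumerate}[{\rm(Q1)}]
\item $L$ is generalized quaternion, of order independent of $L$. Let $z(L)$ denote its involution.
\item If $L\ne L'$, then $|L\cap L'|\le2$.
\item Each element of $C_S(z(L))$ which is $\F$-conjugate into $L'\sm Z(L')$ normalizes $L$.
\item If $z=z(L)=z(L')$, then each $C_\F(z)$-conjugate of an element of $L$ lies in $L'$ or centralizes $L'$.
\end{enumerate}
\end{Defi}

We say that $\F$ is \emph{of odd Lie type} if it is the fusion system of a finite simple group of Lie type in odd characteristic. The next theorem records three classifications, specialized to simple systems.

\begin{Thm}\label{t:known}
Assume $\F$ is simple and not of odd Lie type, and that $|S|>2$.
\begin{enuma}
\item {\rm(\cite[Theorem 1]{A3}; see also \cite[\S5]{HL})} If some $\F$-conjugacy class of subgroups is a quaternion fusion packet, then $\F$ is the fusion system of $M_{12}$, $\Sp_6(2)$, or $\Omega_8^+(2)$.
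\item {\rm(\cite[Theorem A]{O2})} If $S$ has sectional rank at most $4$ and rank at most $3$, then $\F$ is the fusion system of $M_{12}$.
\item {\rm(\cite[Theorems 4.3 and 5.1]{AOV})} If $|S|=2^7$ or $2^8$, then $\F$ is the fusion system of $A_{10}$, $M_{22}$, $M_{23}$, $\mathrm{McL}$, $\Sp_4(4)$, $J_2$, $J_3$, or $\mathrm{Ly}$.
\end{enuma}
\end{Thm}

Apart from $J_2$, $J_3$, and $\mathrm{Ly}$, each group named in Theorem \ref{t:known} has a Sylow $2$-subgroup with a self-centralizing elementary abelian normal subgroup. This is how we will exclude them.

\section{Twin blocks}\label{s:twin}

In this section, $\F_0\subsetneqq\F$ are saturated fusion systems over a finite $2$-group $S$. We assume that $\F_0$ contains $C_\F(\Omega_1Z(S))$, and contains $N_\F(U)$ whenever $C_S(U)\le U\nsg S$.

\begin{Prop}\label{p:twin}
There are a fully normalized $\F$-centric subgroup $Q$, and a subgroup $K=O^2(K)$ of a model for $N_\F(Q)$, with the following properties. Here $T=N_S(Q)$, $B=B(T)$, and $V=[Q,K]$.
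\begin{enuma}
\item $T$ normalizes $K$, and $\Aut_K(Q)\nsubseteq\F_0$.
\item $V\le B\cap\Omega_1Z(Q)$, $C_S(V)=Q$, and $N_S(V)=T$.
\item $KBQ/Q\cong\SL_2(q)$ for some $q=2^n$, with Sylow $2$-subgroup $BQ/Q$ and natural module $V/C_V(K)$. The group $KT/Q$ acts faithfully on this module.
\item There is $g\in N_S(B)$ with $V^g\nleq Q$.
\item $N_S(B\cap Q)=T$. If $V\le P\le Q$ and $P\nsg T$, then $N_S(P)\le N_S(B)$.
\end{enuma}
\end{Prop}

\begin{proof}
Call an $\F$-centric subgroup $P$ \emph{bad} if $\Aut_\F(P)\nsubseteq\F_0$. Bad subgroups exist, and none is normal in $S$. Let $j_0$ be the largest value of $j(N_S(P))$ for bad $P$.

\step{Step 1:} We show that
\begin{equation}\label{e:large}
\text{if $P$ is $\F$-centric and $j(P)\ge j_0$, then $\Hom_\F(P,S)\subseteq\F_0$.}
\end{equation}
Take a counterexample $P$ of maximal order. By Alperin's theorem, we can take $P$ bad. All morphisms defined on $N_S(B(P))>P$ lie in $\F_0$, so we can also take $B(P)$ fully normalized. Now $j(P)=j(N_S(P))=j_0$, so $B(P)=B(N_S(P))$ contains its centralizer in $N_S(P)$. Hence it contains its centralizer in $S$. Thus $B(P)$ is $\F$-centric, and is bad by Lemma \ref{l:closed}. So $B(N_S(B(P)))=B(P)$, which forces $B(P)\nsg S$, a contradiction.

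\step{Step 2:} Choose a bad subgroup $Q$, with $T=N_S(Q)$ and $B=B(T)$, so that $(j(T),|B\cap Q|,|T|,|Q|)$ is lexicographically maximal. By \eqref{e:large}, for each $\psi\in\Hom_\F(T,S)$, the subgroup $Q^\psi$ is another such choice, and $N_S(Q^\psi)=T^\psi$. In particular, $Q$ is fully normalized. Also,
\begin{equation}\label{e:centric}
\text{if $C_T(U)\le U\le Q$ and $U\nsg T$, then $U$ is $\F$-centric.}
\end{equation}
Indeed, take $\psi$ with $U^\psi$ fully normalized. Then $C_S(U^\psi)$ is normalized by $Q^\psi$ and meets $T^\psi$ inside $U^\psi$, so it lies in $U^\psi$.

Let $H$ be a model for $N_\F(Q)$, and let $H_0<H$ consist of the elements which induce $\F_0$-automorphisms of $Q$. Choose $G\le H$ minimal with $T\le G\nleq H_0$. Then $G\cap H_0$ is the only maximal subgroup of $G$ containing $T$, and $O_2(G)=Q$ by the choice of $Q$. By the Frattini argument, each normal subgroup of $G$ lying in $H_0$ has its Sylow $2$-subgroup inside $Q$.

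Set $Y=\Omega_1Z(Q)$ and $\bar G=G/C_G(Y)$. Since $\Omega_1Z(S)\le Y$, we have $C_G(Y)\le H_0$. Hence $C_T(Y)=Q$ and $O_2(\bar G)=1$. If $J(T)\le Q$, then $Y\le Z(J(T))$ and $B\le Q$, contrary to \eqref{e:large}. So some member of $\cala(T)$ is an offender on $Y$, and Theorem \ref{t:FF} gives a subgroup $E_1\times\dots\times E_r\ge O^2(\bar G)$.

\step{Step 3:} We show that $r=1$ and $E_1\cong\SL_2(q)$. The group $\overline{J(T)}$ is nontrivial, normal in $\bar T$, and generated by offenders. So it is the product of the subgroups $\bar T\cap E_i$ in the linear case, and is generated by all transpositions in $\bar T$ in the symmetric case. Set $Z_J=\Omega_1Z(J(T))$. As there are no over-offenders, $Y(A\cap Q)\in\cala(T)$ for $A\in\cala(T)$. Hence $Y\le J(Q)\le J(T)$. Since $B$ centralizes $C_Y(J(T))\le Z_J$, and $C_{\bar T}(E_1\cdots E_r)=1$, we get $\bar B=\overline{J(T)}$.

Assume $r>1$, or $E_1$ is symmetric of degree at least $5$. In the linear case, set $\bar K_1=O^2(E_1)$. In the symmetric case, let $\bar K_1=\gen{(0\,1\,2)}$, where $(1\,2)\in\bar B$ and $0$ is the point fixed by $\bar T\cap E_1$. The $T$-conjugates of $\bar K_1$ generate $O^2(\bar G)$, so $\bar K_1\nleq\overline{G\cap H_0}$. Set $Q_1=QC_B(\bar K_1)$. By the Frattini argument, $N_G(Q_1)$ covers $\bar K_1$, so $Q_1$ is bad. But $B$ normalizes $Q_1$ and $B\cap Q_1>B\cap Q$, contrary to the choice of $Q$. Thus $r=1$ and $E_1\cong\SL_2(q)$. Set $V=[Y,E_1]$.

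\step{Step 4:} This step is Baumann's argument. Each $A\in\cala(T)$ satisfies $YZ_J\le\Omega_1Z(J(Q))\le Y(A\cap Q)$, so $[\Omega_1Z(J(Q)),A]\le Y$. As $G=\gen{J(T)^G}T$, it follows that $YZ_J\nsg G$. Hence $Q_0:=C_Q(YZ_J)=B\cap Q$ is normal in $G$.

Since $[Q,B]\le Q_0$, the subgroup $Q/Q_0$ is central in $\gen{B^G}Q/Q_0$. It has the complement $B/Q_0$ in a Sylow $2$-subgroup, so it is a direct factor by Gasch\"utz's theorem. There is a complement containing $B/Q_0$. This is clear if $q=2$. If $q>2$, it holds because $B=B(BQ)$ is normalized by an element of odd order in $\gen{B^G}$ acting without fixed points on $B/Q_0$. In the preimage of such a complement, choose $L\ge B$ minimal subject to covering $E_1$. Then $B$ is a Sylow $2$-subgroup of $L$, $O_2(L)=Q_0$, and the Frattini quotient of $L/Q_0$ is $\SL_2(q)$.

\step{Step 5:} Let $U\le Q_0$ be the largest subgroup of $B$ normal in both $L$ and $N_S(B)$. If $C_B(U)\le U$, then $Z_J\le U$, so $C_T(U)\le U$, and $U$ is bad by \eqref{e:centric} and Lemma \ref{l:closed}. Then $B(N_S(B))=B$, so $B\nsg S$ and $U\nsg S$, a contradiction. Thus $C_B(U)\nleq U$, and $C_B(U)\nleq Q_0$ by maximality of $U$. So $C_L(U)$ covers $E_1$, and $O^2(L)$ centralizes $U$.

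No nontrivial characteristic subgroup of $B/U$ is normal in $L/U$. By Theorem \ref{t:push}, $[Q_0,O^2(L)]=V$, and hence $[Q,O^2(L)]=V$. The normal subgroup $C_G(Q/V)$ is thus not in $H_0$, so it contains $K:=O^2(G)$. Therefore $C_G(V)=Q$, and (a), (b), and (c) follow. If $\gen{V^{N_S(B)}}$ were in $Q$, it would be normal in $L$ and so lie in $U$, which is impossible. This proves (d). Finally, $Q_0$ and $PC_S(P)$, for $P$ as in (e), are normal in $G$, and are bad by \eqref{e:centric} and Lemma \ref{l:closed}. So (e) follows from the choice of $Q$.
\end{proof}

We call a subgroup $V$ obtained in this way a \emph{twin block}. By Step 2, its image under any $\F$-morphism defined on $\gen{T,g}$ is again a twin block. Keep the above notation, and set
\[ V'=V^g,\qquad D=VV',\qquad Z=Z(D),\qquad C=C_S(D),\qquad R=C_Q(K). \]

\begin{Lem}\label{l:D}
\begin{enuma}
\item $Z=V\cap V'=[D,D]$ has index $q$ in $V$, and $D\le B\le DC$.
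\item $\Phi(Q)\le R$. The elements of $DC$ with square in $R$ are those of $VC\cup V'C$.
\item Let $D\le P\le DC$. Let $V^*\le P$ be elementary abelian, and assume that $C_P(V^*)$ has index $q$ in $P$ and equals $C_P(y)$ for each $y\in V^*\sm Z(P)$. Then $V^*\le C$, or $C_P(V^*)$ is $C_P(V)$ or $C_P(V')$.
\item $g$ exchanges $V$ and $V'$, and $N_S(D)=T\gen g$ contains $T$ with index $2$. All other $N_S(B)$-conjugates of $V$ lie in $C$.
\item $Q=VC=VR$ and $C=ZR$. The group $T/DC$ is cyclic, and acts faithfully by field automorphisms on $V/Z$ and on $Z/(Z\cap R)$.
\end{enuma}
\end{Lem}

\begin{proof}
\textbf{(a)} By Lemma \ref{l:module}(a), $|V:C_V(V')|=q$, and by symmetry $|V':C_{V'}(V)|=q$. So $B=V'(B\cap Q)=V(B\cap Q^g)$, and (a) follows from the same lemma.

\textbf{(b)} For $y\in K$, the map $x\mapsto[x,y]$ is a homomorphism $Q\to V$, so $\Phi(Q)\le R$. Also, $(uu'c)^2=[u,u']c^2$ for $u\in V$, $u'\in V'$, $c\in C$, and $[u,u']\notin R$ when $u,u'\notin Z$.

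\textbf{(c)} Let $y\in V^*\sm C$. By (b) we can assume $y=uc$ with $u\in V\sm Z$ and $c\in C$. For $b\in P\sm Q$, we have $[u,b]\notin R$ and $[c,b]\in R$. So $C_P(y)\le P\cap Q=C_P(V)$, and these groups have the same index.

\textbf{(d)} Apply (c) to $P=B$ and $V^*=V^s$, for $s\in N_S(B)$. By Proposition \ref{p:twin}(e), either $V^s\le C$ or $s\in T\cup Tg$. So $V'$ is the only such conjugate which does not commute with $V$, and (d) follows.

\textbf{(e)} Since $Q\le T=T^g$ centralizes $Z$, Proposition \ref{p:twin}(c) gives $Q\le BQ^g=VQ^g$. Hence $Q=VC$ and $DC=BQ$, which also proves the last statement. Choose $y\in K$ not normalizing $BQ$. Then $\gen{D,D^y}$ covers $KBQ/Q$ and contains $V=[Q,K]$, so it contains $K$. Thus $C\cap C^y\le R$. Since $|Q:C\cap C^y|\le q^2=|V:V\cap R|$, we get $R=C\cap C^y$ and $Q=VR$.
\end{proof}

\begin{Lem}\label{l:J}
Assume $q\ge4$. Let $D\le P\le S$, and assume that distinct $P$-conjugates of $D$ commute. Then $D\le J(P)\le DC$.
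\end{Lem}

\begin{proof}
Fix $A\in\cala(P)$, set $A_0=A\cap DC$, and let $1=a_1,\dots,a_m$ represent the cosets of $N_A(D)$ in $A$. By Lemma \ref{l:D}, $|A:A_0|\le4m$, and we can assume $A_0\le Q$. Then $A_0V^{a_1}\cdots V^{a_m}$ is elementary abelian. So $|M:M\cap A|\le|A:A_0|$ for each $M\le V^{a_1}\cdots V^{a_m}$.

If $m>1$, take $M=V^{a_2}\cdots V^{a_m}$. An element of $M\cap A$ centralizes $D$, hence each $D^{a_i}$. So it lies in $Z^{a_2}\cdots Z^{a_m}\le\Phi(Q)\le R$, and hence in each $R^{a_i}$. Thus $|M:M\cap A|\ge q^{2(m-1)}>4m$, a contradiction.

So $m=1$; take $M=V$. An element of $A\sm T$ centralizes no element of $V\sm Z$, and an element of $(A\cap T)\sm DC$ acts nontrivially on both $V/Z$ and $Z$. So $|V:V\cap A|\ge2|A:A_0|$ if $A\ne A_0$. Thus $A=A_0=VC_A(D)$, and $V'C_A(D)\in\cala(P)$ as well.
\end{proof}

\begin{Prop}\label{p:closure}
The group $X=\gen{V^S}$ is the product of the $S$-conjugates of a subgroup $\Delta\ge D$, and distinct conjugates commute. If $q\ge4$, then $\Delta=D$. If $q=2$, then $\Delta$ is dihedral, and its four-subgroups are the $N_S(\Delta)$-conjugates of $V$. In both cases, each elementary abelian normal subgroup of $S$ centralizes $X$.
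\end{Prop}

\begin{proof}
Call a subgroup $P\ge N_S(D)$ \emph{good} if the first three sentences hold with $P$ in place of $S$. Thus $N_S(D)$ is good. When $q=2$, the product $X_P=\gen{V^P}$ is then direct, since $Z\nleq R$ while the centers of the other factors lie in $\Phi(Q)\le R$.

We first prove the last statement for a good $P$. Let $W\nsg P$ be elementary abelian. By Lemma \ref{l:D}(b), each $g$-invariant elementary abelian subgroup of $DC$ lies in $C$. Hence $W\cap X_P\le Z(X_P)$ if $\Delta=D$, and this is clear if $\Delta$ is dihedral of order at least $16$. So $W$ centralizes $X_P/Z(X_P)$. It therefore normalizes $V$ and centralizes $V/Z$. Thus $W\le DC$, so $W\le C$, and $W$ centralizes $X_P$.

\step{Case 1: $q\ge4$.} Set $J=J(T)$ and $P_0=J\cap Q$. By Lemma \ref{l:J}, $D\le J\le DC$. Now $V'$ is the only $N_S(B)$-conjugate of $V$ outside $P_0$, so $N_S(P_0)=T$ by Proposition \ref{p:twin}(e). By Lemma \ref{l:D}(c), each $s\in N_S(J)$ either normalizes $D$ or satisfies $D^s\le C$. So $N_S(J)$ is good. By Lemma \ref{l:J}, $J(N_S(J))=J$, and hence $N_S(J)=S$.

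\step{Case 2: $q=2$.} Here $D\cong D_8$, $Q=V\times R$, and $T=D\times R$. Write $Z=\gen v$ and $V=\gen{u,v}$, and let $x\in D$ have order $4$. Since $C_T(u)=Q$, we have $C_S(u)=Q$.

Let $P$ be good, and let $A$ be the cyclic subgroup of index $2$ in $\Delta$. Then $\Delta R=\Delta\rtimes R$ has index $2$ in $N_P(\Delta)=C_P(v)$, and the elements outside it exchange the two classes of four-subgroups of $\Delta$. If $d\in\Delta$, $r\in R$, and $(dr)^2\in R$, then $d^r=d^{-1}$. As $r$ centralizes $x$, this gives
\begin{equation}\label{e:dr}
(dr)^2\in R\quad\Longrightarrow\quad d\in Z,\ \text{ or }\ d\notin A\text{ and }d^r=d.
\end{equation}

Assume $P<S$, and choose $s\in N_S(P)\sm P$ with $s^2\in P$. It suffices to show that $P\gen s$ is good. This is clear if $X_P$ commutes with $X_P^s$. Otherwise, some factor $\Delta'$ of $X_P^s$ does not commute with $\Delta$. Each of $X_P$ and $X_P^s$ centralizes the center of the other, and so normalizes its factors. Hence $v\in[\Delta,\Delta']\le\Delta\cap\Delta'$, and $Z(\Delta')=\gen v$. So $\Delta'$ is unique. Let $u'$ be a noncentral involution in $\Delta'$; all of these are $C_P(v)$-conjugate.

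Suppose $u'\in\Delta R$. If $u'$ centralizes $x$, then $\Delta'\le Q$ by \eqref{e:dr}, which is impossible since $v\notin\Phi(Q)$. If $u'$ inverts $x$, then by \eqref{e:dr} we can assume $C_\Delta(u')=V$. Now $C_S(u')=Q^y$ for some $y\in Ps$. This group lies in $P$ and normalizes $\Delta'$, so it normalizes $\Delta$ and $V$. Hence $Q^y\le C_T(u')\le Q$ and $y\in T\le P$, a contradiction.

So $u'\notin\Delta R$, and $uu^{u'}$ generates $A$. Then $\Delta\Delta'=\gen{u,u'}$ is dihedral of order $2|\Delta|$, and its four-subgroups are those of $\Delta$ and of $\Delta'$. Thus $P\gen s$ is good.
\end{proof}

\section{A criterion for there to be only one factor}\label{s:one}

We begin with a consequence of Section \ref{s:twin} for arbitrary saturated systems.

\begin{Lem}\label{l:W}
Let $\F_1\subseteq\F$ be saturated fusion systems over a finite $2$-group $S$. Let $W\nsg S$ be elementary abelian, and contained in each $U\nsg S$ with $C_S(U)\le U$. If $\Aut_\F(P)\subseteq\F_1$ for all $P\ge W$, then $\F_1=\F$.
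\end{Lem}

\begin{proof}
Set $Z_0=\Omega_1Z(S)$. By induction on $|S|$, applied to $WZ_0/Z_0$, we have $C_{\F_1}(Z_0)/Z_0=C_\F(Z_0)/Z_0$. If $P\ge Z_0$ is fully normalized in $C_\F(Z_0)$, the $\F$-automorphisms of $P$ which are trivial on $Z_0$ and on $P/Z_0$ lie in $\Aut_S(P)$. Hence $C_{\F_1}(Z_0)=C_\F(Z_0)$. If $\F_1\ne\F$, then Section \ref{s:twin} applies with $\F_0=\F_1$. But then $W\le C_S(V)=Q$ by Proposition \ref{p:closure}, contrary to Proposition \ref{p:twin}(a).
\end{proof}

\emph{From here to the end of Section \ref{s:quat}, $\F_0\subsetneqq\F$ is a saturated subsystem which contains all members of $\calp(\F)$.} We keep the notation of Section \ref{s:twin}. Let $\Delta=\Delta_1,\dots,\Delta_k$ be the $S$-conjugates of $\Delta$, and set
\[ S_i=N_S(\Delta_i),\qquad S_0=\bigcap_{i=1}^kS_i,\qquad N=N_1=\bigcap_{s\in S_1}R^s. \]
Let $N_i\nsg S_i$ be the corresponding conjugates of $N$, and set $M_i=\bigcap_{l\ne i}N_l$. Subscripts are used in the same way for other objects attached to $\Delta$. Let $\cali$ be the set of all $\F$-conjugates of elements of $Z^\#$. By conjugation in $K$, it contains all involutions of each $\Delta_i$.

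\begin{Lem}\label{l:N}
We have $\Phi(C_S(\Delta_i))\le N_i\le C_S(\Delta_i)$, $\bigcap_iN_i=1$, and $\Delta_i\cap N_i=1$. The product $X=\Delta_1\cdots\Delta_k$ is direct, and $C_S(X)$ is elementary abelian. No elementary abelian normal subgroup of $S$ is self-centralizing.
\end{Lem}

\begin{proof}
The inclusions follow from $\Phi(Q)\le R\le C_S(V)$. If $\bigcap_iN_i\ne1$, then $K$ centralizes an involution in $Z(S)$, contrary to Proposition \ref{p:twin}(a). Since $Z_i\le\Phi(\Delta_i)$, we have $Z_i\le M_i$, so $Z_i\cap N_i=1$. The remaining statements follow from this and Proposition \ref{p:closure}.
\end{proof}

\begin{Prop}\label{p:one}
Assume that $\F$ is simple, and that
\begin{enumerate}[{\rm(i)}]
\item $\cali\subseteq M_1\cup\dots\cup M_k$;
\item each element of $\cali$ has a fully centralized conjugate in $Z$; and
\item $tz\in\cali\cup\{1\}$ for all $t\in\cali\cap M_1$ and $z\in C_Z(t)$.
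\end{enumerate}
Then $k=1$.
\end{Prop}

\begin{proof}
Assume $k>1$. The $M_i$ are normal in $S_0$, and their product is direct. So two elements of $\cali$ lie in the same $M_i$ if they do not commute, or if their product is in $\cali\cup\{1\}$. We claim the converse. Fix an involution $z_1\in Z\cap Z(S_1)$, and let $t,t'\in\cali\cap M_1$ commute. Choose $\varphi\in\Hom_\F(C_S(t),S)$ with $t^\varphi\in Z$. By (iii), $tz_1$ and $z_1t'$ lie in $\cali\cup\{1\}$. Hence $z_1^\varphi\in M_1$, and then $t'^\varphi\in M_1$. By (iii) again, $tt'\in\cali\cup\{1\}$. Thus the relation of lying in the same $M_i$ is preserved by all $\F$-morphisms.

Let $\calh$ be the set of subgroups which meet every $\cali\cap M_i$. It is closed under overgroups and $\F$-conjugacy. Each morphism $\varphi$ between its members induces a permutation $\pi(\varphi)$ of $\{1,\dots,k\}$, compatibly with composition and restriction, and $\pi(c_s)=1$ exactly when $s\in S_0$. Let $\F_1$ be the subsystem generated by these morphisms. Then $\F_1$ is $\calh$-saturated, and $S_0$ is strongly closed in $\F_1$.

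Set $W=\gen{z_1^S}\le Z(S_0)$; thus $W\in\calh$. If $P\notin\calh$ is $\F_1$-centric, choose $y\in N_W(P)\sm P$. Then $y$ centralizes $P\cap S_0$ and $P/(P\cap S_0)$, so it represents a nontrivial element of $O_2(\Out_{\F_1}(P))$. By Theorem \ref{t:sat}, $\F_1$ is saturated.

If $U\nsg S$ does not centralize $W$, some $s\in U$ moves $\Delta$, and $z_1\in[\Delta,s,\Delta]\le U$. So $W$ satisfies the hypothesis of Lemma \ref{l:W}, and $\F_1=\F$. By the last paragraph, $\calh$ contains all $\F$-centric $\F$-radical subgroups. Lemma \ref{l:normal} now gives a normal subsystem over $S_0$, where $1<S_0<S$. This is a contradiction.
\end{proof}

\section{Twin blocks over fields of order at least $4$}\label{s:big}

Throughout this section, $q\ge4$. Thus $\Delta=D$ and $N=R\cap R^g$.

\begin{Lem}\label{l:Delta}
\begin{enuma}
\item $C=Z\times N$. There is $h\in K$ of order $q-1$ which normalizes $\Delta$, acts on $\Delta/Z$ without nontrivial fixed points, and is transitive on $(Z/(Z\cap R))^\#$.
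\item Either $Z\cap R=1$ and $\Delta$ is a Sylow $2$-subgroup of $\SL_3(q)$, or $|Z|=q^2$ and $\Delta$ is a Sylow $2$-subgroup of $\Sp_4(q)$.
\item $S_1$ induces a cyclic group on $Z$. If $s\in S_1$ induces an involution, then $[Z,s]=C_Z(s)$. If $C_{S_1}(Z)>\Delta N$, then $|Z|=q$.
\item Let $t\in C_{S_1}(Z)\sm\Delta N$, with $t^2\in Z$, and set $A_t/Z=C_{\Delta/Z}(t)$. Then $A_t$ is homocyclic of exponent $4$ and order $q^2$, and is inverted by $t$.
\item Each involution $s\in S_1\sm\Delta N$ is $\Delta$-conjugate to every element of $sC_Z(s)$.
\end{enuma}
\end{Lem}

\begin{proof}
\textbf{(a)} Let $h\in K$ of order $q-1$ normalize $P=\Delta C$, and set $h'=h^g$. Both normalize $Z$ and $C$, and centralize $C/Z$. By Lemma \ref{l:D}(b), both normalize $Q$. The stabilizer of $Q$ in $\Out_\F(P)$ has the cyclic Sylow $2$-subgroup $T/P$. So the image $O$ of $\gen{c_h,c_{h'}}$ in $\Out(P)$ has odd order. It acts on $Z(P/Z)=\Delta/Z\times Z(C/Z)$, centralizing the second factor. Thus $[Z(P/Z),O]$ has order at most $q^2$. It contains $V/Z$ and $V'/Z$, so it is $\Delta/Z$. This proves the statements about $h$. Coprime action of $O$ on $C/\Phi(C)$ gives $C=Z(R\cap R^g)=Z\times N$.

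\textbf{(b)} By Lemma \ref{l:module}(b), we can identify $V/Z$ and $V'/Z$ with $\mathbb F_q$, and $Z$ with $\mathbb F_q^2/Y_0$, so that $[a,b]=(ab,ab^2)$. Here $Y_0\le\mathbb F_q\times0$, and $Z\cap R$ is the image of $\mathbb F_q\times0$. For $a,b\ne0$, the commutator $[a,b]$ lies in neither $R$ nor $R^g$. If $Y_0\ne0$, every element of $Z\sm R$ is such a commutator. Then $Z\cap R^g\le Z\cap N=1$, and we are in the first case. If $Y_0=0$, we are in the second, and $Z\cap R^g=0\times\mathbb F_q$.

\textbf{(c)} In the first case, $S_1$ acts semilinearly on $Z\cong\mathbb F_q$ by Lemma \ref{l:module}(c). In the second, $g$ exchanges the two coordinate axes of $Z$. So the maps $\alpha\colon V/Z\to V'/Z$ and $\beta\colon V'/Z\to V/Z$ induced by $g$ satisfy $\alpha(a)\beta(b)=\gamma(ab^2)$ for some additive bijection $\gamma$. By Lemma \ref{l:module}(c), the field automorphism induced by $g^2$ is an odd power of the Frobenius map. Hence $S_1=\Delta N\gen g$. The rest follows from Lemma \ref{l:D}(e).

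\textbf{(d)} The element $t$ exchanges $V$ and $V'$. So $A_t$ consists of the elements $uu^tz$ with $u\in V$ and $z\in Z$. These are inverted by $t$, and have order $4$ if $u\notin Z$.

\textbf{(e)} This follows from (c) if $[Z,s]\ne1$, and from (d) otherwise.
\end{proof}

\begin{Lem}\label{l:weak}
Every $\F$-conjugate of $\Delta$ is one of the $\Delta_i$.
\end{Lem}

\begin{proof}
Call a morphism \emph{orderly} if it sends each $\Delta_i$ in its domain to some $\Delta_l$. Suppose some morphism $\varphi$ is not orderly, and choose it with domain $E$ of maximal order. By Alperin's theorem, we can assume that $\varphi\in\Aut_\F(E)$, where $E$ is fully normalized. After conjugating by a morphism defined on $N_S(J(E))$, we can also assume that $P=J(E)$ is fully normalized.

By Lemma \ref{l:J}, each $\Delta_i\le E$ is a direct factor of $P$. Let $\calo$ be the set of subgroups $\Delta_i^\beta Z(P)$, for $\Delta_i\le E$ and $\beta\in\Aut_\F(P)$. By Lemma \ref{l:D}(c), distinct members of $\calo$ commute.

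\step{Step 1:} \emph{If $\Delta_i,\Delta_l\le E$ and $\Delta_i^\beta Z(P)=\Delta_lZ(P)$, then $\Delta_i^\beta=\Delta_l$.} Let $\Gamma_i\le\Aut_\F(P)$ consist of the elements which act trivially on the set $\calo$ and on $Z(P)/Z_i$. This subgroup is subnormal, so $\Gamma_i\cap\Aut_S(P)$ is a Sylow $2$-subgroup of it, and this normalizes $\Delta_i$. By Gasch\"utz's theorem, $Z(P)/Z_i$ has a $\Gamma_i$-invariant complement in $\Delta_iZ(P)/Z_i$. Since $h_i$ induces an element of $\Gamma_i$, this complement is $\Delta_i/Z_i$. So $\Delta_i/Z_i=[\Delta_iZ(P)/Z_i,\Gamma_i]$. The claim follows, as $\Gamma_i^\beta=\Gamma_l$.

\step{Step 2:} If $X\le E$, then $\calo=\{\Delta_iZ(P)\}$ because $C_S(X)$ is abelian, and $\varphi$ is orderly by Step 1. So there is $y\in N_X(E)\sm E$. We claim that $y$ acts trivially on $\calo$.

Otherwise, some $\Delta^*=\Delta_i^\beta$ commutes with $\Delta^{*y}$. Then $[\Delta^*,\Delta^*]=[\Delta^*,y,\Delta^*]\le X$. Take $d,e\in\Delta^*$ with $\zeta=[d,e]\ne1$. The elements $a=[d,y]$ and $b=[e,y]$ of $X$ centralize $\zeta$, and $[a,b]=[\zeta,y]$. Consider the coordinate of $\zeta$ in a factor $\Delta_l$. If it is central, then $[\zeta,y]$ has trivial coordinate there. If not, its centralizer in $\Delta_l$ is abelian, so $[a,b]$ has trivial coordinate. Hence $\zeta=\zeta^y$ lies in the commutator subgroup of $C_P(\Delta^*)$. But that subgroup meets the direct factor $\Delta^*$ trivially. This proves the claim.

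Let $\Gamma$ be the kernel of the action of $\Aut_\F(E)$ on $\calo$. By the Frattini argument, $\varphi=\gamma\psi$, where $\gamma\in\Gamma$ and $\psi$ normalizes $\Gamma\cap\Aut_S(E)$. Then $\gamma$ is orderly by Step 1, and $\psi$ is orderly since it extends to $E\gen y$. This is a contradiction.
\end{proof}

\begin{Lem}\label{l:k=1}
If $\F$ is simple, then $k=1$.
\end{Lem}

\begin{proof}
We check the conditions in Proposition \ref{p:one}. By Lemma \ref{l:weak}, $h$ and $h^g$ normalize each $\Delta_l$, and hence centralize it if $l\ne1$. So $\Delta_i\le M_i$. Also, a morphism defined on the centralizer of an element of $Z(X)$ permutes the $\Delta_i$. This proves (ii). It also shows that no element of $Z(X)$ with two nontrivial coordinates lies in $\cali$. By conjugation in the groups $K_i$, the same holds for elements of $X$. Next,
\begin{equation}\label{e:KL}
\cali\cap\Delta N\subseteq\Delta\cup N.
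\end{equation}
To see this, let $t=dn\in\cali$, where $1\ne d\in\Delta$ and $n\in N$. We can assume $d\in Z$. Take $\varphi$ defined on $C_S(t)$ with $t^\varphi\in Z$. If $\Delta^\varphi=\Delta$, then $t\in\Delta$. Otherwise, note that $h$ or $h^g$ moves $d$, so $tz\in\cali$ for some $z\in Z^\#$. But $(tz)^\varphi$ has two nontrivial coordinates. This proves \eqref{e:KL}. Condition (iii) follows from \eqref{e:KL} and Lemma \ref{l:Delta}(e).

For (i), fix $t\in\cali$ and $\varphi\in\Hom_\F(C_S(t),S_1)$ with $\zeta=t^\varphi\in Z$. We have
\begin{equation}\label{e:b}
b\in C_S(t)^\#,\quad tb\in\cali,\quad b\notin\cali\qquad\Longrightarrow\qquad b^\varphi\in\zeta N.
\end{equation}
Indeed, $(tb)^\varphi\in\Delta N$ by Lemma \ref{l:Delta}(e), and $(tb)^\varphi\notin\Delta$, so \eqref{e:KL} applies.

If $t$ moves some $\Delta_i$, then \eqref{e:b} applies to $b=zz^t$ for all $z\in Z_i^\#$. This is impossible, since three of these elements have product $1$. So $t\in S_0$. By \eqref{e:KL}, it remains to exclude the case where $t\notin\Delta_iN_i$ and $t\notin\Delta_lN_l$ for some $i\ne l$.

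In that case, \eqref{e:b} applies to $b_ib_l$ for all $b_i\in C_{Z_i}(t)^\#$ and $b_l\in C_{Z_l}(t)^\#$. If $|C_{Z_i}(t)|\ge4$, the elements $b_i^\varphi$ lie in a single coset of $N$, which must be $N$. Then $(tb_i)^\varphi$ contradicts \eqref{e:KL}. So $|C_{Z_i}(t)|=|C_{Z_l}(t)|=2$. Hence $|Z|=q=4$, and $S_1/\Delta N$ is abelian, being of order at most $4$. As $Z_i$ is a free $\gen t$-module, $C_{\Delta_i}(t)$ covers $C_{\Delta_i/Z_i}(t)$. It is nonabelian: this is clear if $t$ normalizes $V_i$, and otherwise $[u_1u_1^t,u_2u_2^t]=[[u_1,u_2^t],t]$ for $u_1,u_2\in V_i$. So $b_i$ is a commutator in $C_S(t)$, and $b_i^\varphi\in\Delta N$. Since $b_i,tb_i\in\cali$, \eqref{e:KL} gives $b_i^\varphi\in\Delta$. Likewise $b_l^\varphi\in\Delta$. Thus $b_ib_l\in\cali$, a contradiction.
\end{proof}

\begin{Thm}\label{t:big}
If $\F$ is simple and $q\ge4$, then $\F$ is the fusion system of $J_3$.
\end{Thm}

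\begin{proof}
By Lemma \ref{l:k=1}, $S=S_1$, $N=1$, and $\cala(S)=\{V,V'\}$. Assume first that $|Z|>4$. The subgroup $T$ is characteristic of index $2$ in $S$, and the focal subgroup of $\F$ is $S$. So there is an essential subgroup $E\nleq T$ such that $E\cap T$ is not $\Aut_\F(E)$-invariant. In particular, $\Delta\nleq E$.

\step{Step 1: $Z\le E$.} Otherwise, take $y\in N_Z(E)\sm E$. Since $E/C_E(Z)$ is cyclic, $y$ induces a transvection on $E/\Phi(E)$, with center represented in $Z\cap E$. So $|N_S(E):E|=2$. By the Baer--Suzuki theorem, there is $\beta\in\Aut_\F(E)$ such that $y$ moves the image of this center under $\beta$. Thus if $z\in Z\cap E$ represents the center and $d=z^\beta$, then $E=C_E(Z)\gen d$. Hence $[Z,E]=C_Z(d)\le Z(E)$. So $Z$ normalizes $E$, and we can choose $z\in Z(E)$. Then $d$ centralizes $Z\cap E$, which has index $2$ in $Z$. By Lemma \ref{l:Delta}(c), $|Z|=4$, a contradiction.

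\step{Step 2: $Z$ is $\Aut_\F(E)$-invariant.} Let $Z^*\ne Z$ be an $\Aut_\F(E)$-conjugate. Since $E\nleq T$, we have $Z^*\cap\Delta\le Z$. Each of $Z$ and $Z^*$ induces a group of order at most $2$ on the other, so $[Z,Z^*]=1$ by Lemma \ref{l:Delta}(c). Thus $|Z|=q=2^n$ with $n\ge3$, and $Y=ZZ^*=Z\gen t$ for an involution $t$ as in Lemma \ref{l:Delta}(d). The conjugates of $Z$ commute pairwise and $C_S(Y)=Y$, so $Y$ is $\Aut_\F(E)$-invariant.

The group $A_t$ induces all transvections of $Y$ with axis $Z$. By the extension axiom, $h|_Z$ extends to some $\hat h\in\Aut_\F(C_S(Z))$. After composing with conjugation in $\Delta$, we can assume $\hat h$ normalizes $Y$. It is transitive on the hyperplanes of $Z$. Since $\Aut_\F(Y)$ moves $Z$, it is thus transitive on the hyperplanes of $Y$, and equals $\GL_{n+1}(2)$. A fully normalized conjugate of $Y$ then has normalizer of order at least $2^{(n+1)(n+2)/2}$. Since $|S|$ divides $2^{3n+1}n$, this conjugate is normal in $S$. By Proposition \ref{p:closure} it lies in $Z$, which is absurd.

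\step{Step 3: $E\cap\Delta$ is $\Aut_\F(E)$-invariant.} Otherwise, some $a\in E\cap\Delta$ is sent to an element $t$ as in Lemma \ref{l:Delta}(d). All such elements lie in $tA_t$ and have the same square. This square is fixed by an extension $\hat h$ of $h|_Z$, so it is trivial. We can thus assume $a\in V\sm Z$.

Every conjugate of $Z\gen a$ in $N_\F(Z)$ is self-centralizing or has centralizer $V$ or $V'$. So $Z\gen a$ is fully centralized in $N_\F(Z)$. By the extension axiom, the isomorphism $Z\gen t\to Z\gen a$ extends to an embedding of $A_t\gen t$ in $C_S(Z)\cap N_S(Z\gen a)=\Delta$. The image of $tA_t$ consists of involutions. So modulo $Z$, it is a coset of size $q\ge4$ inside $V/Z\cup V'/Z$. It therefore lies in $V/Z$, which is impossible since it does not contain $1$.

\smallskip
By Steps 1--3, an element of $N_\Delta(E)\sm E$ contradicts Lemma \ref{l:ess}. Hence $|Z|=4$, $|\Delta|=2^6$, and $|S|=2^7$ or $2^8$. By Theorem \ref{t:known}(c) and Lemma \ref{l:N}, $\F$ is the fusion system of $J_2$, $J_3$, or $\mathrm{Ly}$. In $J_2$, the automizer of $V\cong(C_2)^4$ is solvable. In $\mathrm{Ly}$ it is $A_7$, in which the stabilizer of an involution of $Z(S)$ is maximal. That stabilizer lies in $\F_0$, and so does $h|_V$, because $h$ normalizes $\Delta\nsg S$. This contradicts Proposition \ref{p:twin}(a), since $Q=V$. Only $J_3$ remains.
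\end{proof}

\section{Fusion of involutions when $q=2$}\label{s:inv}

In this section and the next, $q=2$. As before, $Z=\gen v$, $V=\gen{u,v}$, $A$ is the cyclic subgroup of index $2$ in $\Delta$, and $x\in A$ has order $4$. Set $C_1=C_S(\Delta)$ and $W=\gen{v_1,\dots,v_k}$. Thus $\cali=v^\F$ and $S_1=C_S(v)$, and $\Delta R$ has index $2$ in $S_1$.

We choose $V$, among twin blocks with $q=2$, so that $|\Delta|$ is maximal. Now $|S_1|=|T||\Delta|/4$, and a morphism defined on $S_1$ sends $V$ to a twin block. Hence $v$ is fully centralized.

\begin{Lem}\label{l:S1}
Let $t\in S_1$.
\begin{enuma}
\item If $t^2\in N$, then $t\in C_1$ or $t$ inverts $A$. If also $t\in\Delta R$, then $t\in\Delta C_1$.
\item If $t^2\in vN$ and $t$ inverts $x$, then $t\notin\Delta R$ and $t$ inverts $A$.
\item $|C_1/N|\le4$. If $c\in C_1\sm\gen vN$ and $t\notin\Delta R$, then $c^t\in cvN$.
\end{enuma}
\end{Lem}

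\begin{proof}
If $t\notin\Delta R$ and $t^2\in C_1$, then $t$ inverts the generator $uu^t$ of $A$. Now let $t=dr\in\Delta R$, with $t^2\in N$. If $d\in A$, then by \eqref{e:dr}, $t$ and all of its $S_1$-conjugates centralize $V$, so $t\in C_1$. In general $r^2\in N$, so $r\in C_1$ by this special case. This proves (a). In (b), $t=dr$ would give $r^2\in N$, so $r\in C_1$ and $t^2\in N$. For (c), note that $C_1=\gen v\times C_R(\Delta)$ and $N=C_R(\Delta)\cap C_R(\Delta)^t$ for $t\notin\Delta R$.
\end{proof}

The next lemma is the key to controlling $\cali$.

\begin{Lem}\label{l:key}
If $E_0\le C_1$ is elementary abelian, then $v$ is not a product of elements of $(E_0\cap\cali)\sm\{v\}$.
\end{Lem}

\begin{proof}
Call an elementary abelian subgroup \emph{dependent} if $v$ is a product of other elements of $\cali$ in it. Suppose $E_0\le C_1$ is dependent. Choose it of maximal order, and then with $|N_{S_1}(VE_0)|$ maximal. Write $v=t_1\cdots t_m$, with distinct $t_i\in(E_0\cap\cali)\sm\{v\}$. Set $E=VE_0$ and $H=\Aut_\F(E)$. Then $x$ induces a transvection $\tau\in H$ with center $v$ and axis $E_0$.

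Each $t_i$ is the center of a transvection $\tau_i\in H$. Indeed, take $\varphi\in\Hom_\F(E,S_1)$ with $t_i^\varphi=v$. Then $E^\varphi$ is dependent and larger than $E_0$, so it is not in $C_1$. By Lemma \ref{l:S1}(a), $x$ induces a transvection on it.

\step{Step 1:} \emph{Each transvection $\sigma\in H$ with center $v$ has dependent axis.} This is clear if $\sigma$ fixes $u$, or fixes all $t_i$. Suppose it moves $u$ and $t_i$. Then $\sigma\tau$ is a transvection which centralizes $V$ and moves $t_i$. Its $K$-conjugates show that $t_iV\subseteq\cali$. So $t_iu$ and $t_iuv$ are elements of $\cali$ fixed by $\sigma$.

\step{Step 2:} \emph{$E$ is fully normalized in $C_\F(v)$.} Let $E^*$ be a $C_\F(v)$-conjugate of $E$. It is not in $C_1$, so $E^*=E_0^*\gen t$, where $E_0^*=E^*\cap C_1$ and $t$ inverts $A$. By Step 1, $E_0^*$ is dependent. If $t\in\Delta C_1$, then by maximality of $|E_0^*|$, $E^*$ is the product of $E_0^*$ with a four-subgroup of $\Delta$. So $|N_{S_1}(E^*)|\le|N_{S_1}(E)|$. If $t\notin\Delta R$, then $t^\Delta=tA$, so $E^*$ has at least $|\Delta|/4$ conjugates under $N_{S_1}(E_0^*)$, while $VE_0^*$ has at most that many. Hence $|N_{S_1}(E^*)|\le|N_{S_1}(VE_0^*)|\le|N_{S_1}(E)|$.

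\step{Step 3:} By Step 2, $\Aut_{S_1}(E)$ is a Sylow $2$-subgroup of $C_H(v)$. It preserves the decomposition $E=V\times(E\cap R)$, since $V=E\cap\Delta$. The transvections with center $v$ generate a normal $2$-subgroup of $C_H(v)$, so $\tau$ is the only one. Hence $C_H(v)$ normalizes $E_0$. In the same way, $\tau$ is the only transvection in $H$ with axis $E_0$. By Gasch\"utz's theorem, $E_0=\gen v\times E_1$ for some $C_H(v)$-invariant subgroup $E_1$.

Each $\tau_i$ normalizes $E_0$, so it commutes with $\tau$ and fixes $v$. It acts nontrivially on $E_0$, and hence $t_i\in E_1$. Thus $v\in E_1$, a contradiction.
\end{proof}

Define the \emph{width} of an involution $t\in S$ to be the number of $i$ such that $t$ does not centralize $\Delta_i$. For each such $i$, either $t$ moves $\Delta_i$, or $t$ inverts $x_i$ and is conjugate to $tv_i$ by $x_i$. If $t$ moves $\Delta_i$, then $V_{i,t}=\{yy^t\mid y\in V_i\}$ is a four-group centralized by $t$, and $tV_{i,t}\subseteq t^X$.

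\begin{Lem}\label{l:width}
\begin{enuma}
\item $\cali\cap C_S(X)=\{v_1,\dots,v_k\}$.
\item Let $E\le S$ be elementary abelian, and let $t\in E$ and $U\le E$ satisfy $tU\subseteq\cali$. Then $|U|\le4$. If $|U|=4$, some transvection in $\Aut_\F(E)$ with center $t$ moves two elements of $U$, and these lie in $\cali$.
\item Each $t\in\cali$ has width at most $2$. If $t$ centralizes $\Delta_i$ but $t\notin N_i$, then $\cali$ contains an element of larger width than $t$.
\end{enuma}
\end{Lem}

\begin{proof}
\textbf{(a)} By Lemma \ref{l:S1}(c), $Z(S)=\gen{v_1\cdots v_k}$. If $\cali\cap C_S(X)$ had elements other than the $v_i$, they would generate a normal subgroup containing $v_1\cdots v_k$. This contradicts Lemma \ref{l:key}.

\textbf{(b)} We can assume $t=v$. By Lemma \ref{l:key}, $|C_U(x)|\le2$. Use the transvection induced by $x$.

\textbf{(c)} The first statement follows from (b). For the second, we can assume that $i=1$ and $t\in vR$. Then $t$ is $K$-conjugate to $tvu$.
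\end{proof}

\begin{Prop}\label{p:narrow}
If $\F$ is simple and $\cali$ has no element of width $2$, then $\F$ is of odd Lie type.
\end{Prop}

\begin{proof}
By Lemma \ref{l:width}(a,c), the conditions in Proposition \ref{p:one} hold. So $k=1$ and $N=1$. By Lemma \ref{l:S1}(a,c), $S$ has rank at most $3$. The group $R$ has at most one involution, and $R/C_R(\Delta)$ is cyclic with $|C_R(\Delta)|\le2$. So $R$ is cyclic. The series $1<A<\Delta\le\Delta R<S$ now shows that $S$ has sectional rank at most $4$. Apply Theorem \ref{t:known}(b) and Lemma \ref{l:N}.
\end{proof}

\section{Quaternion fusion packets}\label{s:quat}

We keep the notation of Section \ref{s:inv}. The first lemma reduces most of the axioms for a packet to a statement about elements of order $4$.

\begin{Lem}\label{l:packet}
Let $\zeta$ be a fully centralized involution. Let $L_1,\dots,L_m$ be pairwise commuting generalized quaternion groups containing $\zeta$, which form a $C_S(\zeta)$-conjugacy class. Assume that the set $\caly$ of elements of order $4$ in $\bigcup L_i$ is a $C_\F(\zeta)$-conjugacy class. Then $\bigcup L_i$ is closed under $C_\F(\zeta)$-conjugacy, and $L_1^\F$ satisfies {\rm(Q1)}, {\rm(Q2)}, and {\rm(Q4)}. It satisfies {\rm(Q3)} if each element of $C_S(\zeta)$ which is $\F$-conjugate into $L_1\sm\gen\zeta$ normalizes every $L_i$.
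\end{Lem}

\begin{proof}
Only the first claim needs proof, since in each axiom we can move $z(L)$ to $\zeta$. Let $L_0$ be the cyclic subgroup of index $2$ in $L_1$, and fix $b\in L_1\sm L_0$. Let $a\in L_0$ have order at least $8$, and let $a^*$ be a $C_\F(\zeta)$-conjugate. By induction on $|a|$, we can assume $a^{*2}\in L_1$. Then $a^*$ normalizes $L_1$, and $a^{*2}\in L_0$, since a square cannot invert the subgroup of order $4$ in $L_0$. So $a^*$ acts on $L_0$ as a power congruent to $1$ modulo $4$. The element $e=[a^*,b]\in L_0$ satisfies $e^{a^*}e=(a^*)^{-4}$. Hence $e\in\gen{a^{*2}}$, and $b$ normalizes $\gen{a^*}$.

The normalizer of $\gen{a^*}$ normalizes $L_1$, so $\gen a$ is fully normalized in $C_\F(\zeta)$. Thus some $\varphi$ in $C_\F(\zeta)$, defined on $\gen{a^*,b}$, sends $\gen{a^*}$ to $\gen a$. Then $b^\varphi\in\caly$ does not centralize $a$, so $b^\varphi\in L_1\sm L_0$. Hence $ba^*\in\caly$. Since $ba^*$ does not centralize $L_0$, it lies in $L_1$, and so does $a^*$.
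\end{proof}

\begin{Prop}\label{p:linear}
If two $\F$-conjugates of $x$ generate $Q_8$, then some $\F$-conjugacy class of subgroups is a quaternion fusion packet.
\end{Prop}

\begin{proof}
Let $\calx$ be the $C_\F(v)$-conjugacy class of $x$. Since $\gen x\nsg S_1$ is fully normalized, some element of $\calx$ inverts $x$.

\step{Step 1:} By Alperin's theorem for $C_\F(v)$, there are a subgroup $E$, essential or equal to $S_1$, and an automorphism $\beta$ of $E$ which sends some $x'\in\calx$ centralizing $x$ to an element inverting $x$. By Lemma \ref{l:ess}, $x\in E$. Set $x^*=x^{\beta^{-1}}$. Then $[x^*,E]\le\gen v$ and $[x^*,x']=v$. Elements of $\calx$ which centralize $x$ lie in $xC_1$ by Lemma \ref{l:S1}(a), and so commute modulo $N$. Therefore $x^*$ inverts $x$.

By Lemma \ref{l:S1}(b), $L=A\gen{x^*}$ is generalized quaternion, $\Delta L$ is semidihedral, $x^*A=(x^*)^\Delta$, and $E\cap\Delta=\gen x$. Take $s\in N_\Delta(E)\sm E$. Then $[E,s]\le\gen x$, so $|N_{S_1}(E):E|=2$ by Lemma \ref{l:ess}. The centralizer in $S_1$ of $x^*$ modulo $\gen vN$ contains $E$ but not $s$, and hence equals $E$. In particular, $N\le E$ and $[x^*,N]=1$.

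By Lemma \ref{l:S1}(b), each element of $S_1$ with square $v$ which inverts $x$ lies in $x^*AC_1$. By Lemma \ref{l:S1}(c), it then lies in $x^*AN$. Applying this to the conjugates of $x^*$, we get $S_1=\Delta E$. Hence $L\nsg S_1$.

\step{Step 2:} The semidihedral group $\Delta L$ has a cyclic subgroup of order $8$ which is normal in $S_1$. Using it, each involution $t\in S_1$ which inverts $x$ is conjugate to $tx$. Since $\gen x$ is fully normalized, we obtain:
\begin{equation}\label{e:tx}
\text{if $t\in\cali$ inverts $x'\in\calx$, then $tx'\in\cali$.}
\end{equation}

Suppose $x'\in\calx\sm\gen x$ centralizes $x$. After inverting $x'$ if necessary, $x'=xr$ for an involution $r\in C_R(\Delta)$. Two applications of \eqref{e:tx} give $uxr\in\cali$ and $ur\in\cali$. By conjugation in $K$, $vr\in\cali$. This is not one of the $v_i$, so $r$ does not centralize $X$, by Lemma \ref{l:width}(a). Hence some element of $\Delta_2\cdots\Delta_k$ conjugates $r$ to $rb$, where $1\ne b\in\gen{v_2,\dots,v_k}$. Now $urb\in\cali$ inverts $x'$, so $uxb\in\cali$. Since $b\in N$, this implies $vb\in\cali$, contrary to Lemma \ref{l:width}(a).

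Thus commuting elements of $\calx$ generate the same subgroup. An element of $\calx$ which inverts $x$ has the form $x^*an$ with $a\in A$ and $n\in N$. It commutes with $x^*a\in\calx$, so $n=1$. Hence $\calx$ is the set of elements of order $4$ in $L\nsg C_S(v)$, and Lemma \ref{l:packet} applies.
\end{proof}

\begin{Prop}\label{p:orth}
Assume that no two $\F$-conjugates of $x$ generate $Q_8$, and that $\cali$ has an element of width $2$. Then some $\F$-conjugacy class of subgroups is a quaternion fusion packet.
\end{Prop}

\begin{proof}
\textbf{Step 1: The involution $w$.} Let $t\in\cali$ act nontrivially on $\Delta_1$ and $\Delta_2$, and set $w=v_1v_2$. Then $tw\in\cali$. We claim that $\Aut_\F(W)$, which permutes the $v_i$, contains the transposition $(v_1\,v_2)$. This is clear if $t$ exchanges $\Delta_1$ and $\Delta_2$. Otherwise, Lemma \ref{l:width}(b) gives a transvection $\tau$ of $W\gen t$, with center $t$, which moves $v_1$ and $v_2$. It fixes $v_i$ for $i\ge3$, since $tv_i\notin\cali$ by Lemma \ref{l:width}(c). Then $\tau c_{x_1x_2}\tau$ induces the transposition.

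Some $\Aut_\F(W)$-conjugate of this transposition lies in $\Aut_S(W)$. Renumber so that this conjugate is $(v_1\,v_2)$, and replace $w$ by its conjugate $v_1v_2$. Then $S_1=S_2$ has index $2$ in $S_w:=C_S(w)$.

We claim that $w$ is fully centralized. Let $\varphi\in\Hom_\F(S_w,S)$. For $i=1,2$, $V_i^\varphi$ is a twin block, so $v_i^\varphi$ lies in an elementary abelian normal subgroup of $S$. By Proposition \ref{p:closure} and Lemma \ref{l:width}(a), $v_i^\varphi\in\{v_1,\dots,v_k\}$. So $|C_S(w^\varphi)|\le2|S_1|$, as required. Set
\[ \F_w=C_\F(w),\qquad\cali_w=\{t\in S_w\mid t,tw\in\cali\},\qquad M=S_w\cap\bigcap_{i\ge3}N_i. \]
The set $\cali_w$ is $\F_w$-invariant. By the choice of $w$, it properly contains $\{v_1,v_2\}$.

\step{Step 2: The set $\cali_w$.} Let $t\in\cali_w\sm\{v_1,v_2\}$. If $t\in S_1$, then $t$ inverts both $x_1$ and $x_2$, by Lemma \ref{l:key} and the relation $v_1v_2\cdot t\cdot tw=1$. We call $t$ an \emph{inverter} in this case, and a \emph{swapper} if $t\notin S_1$. By Lemma \ref{l:width}(c), $\cali_w\subseteq M$.

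Apply Lemma \ref{l:width}(b), with $U=\gen{v_1,v_2}$ for an inverter and $U=V_{1,t}$ for a swapper, and recall that $w\notin\cali$. This shows that all elements of $\cali_w$ are $\F_w$-conjugate to $v_1$. It also shows that $dd^t$ is an inverter whenever $t$ is a swapper and $d\in\Delta_1$ is a noncentral involution.

Set $y=x_1x_2$ and $y'=x_1x_2^{-1}$. Each inverter $t$ has an $S_1$-conjugate $t'\in ty(N_1\cap N_2)$. If $|\Delta|\ge16$, conjugate by an element of $A_1A_2$ with square $y$. If $|\Delta|=8$, then $|S_i:\Delta_iN_i|\le4$, so $[S_i,S_i]\le\gen{x_i}N_i$. Thus $s\mapsto[t,s]$ induces a homomorphism from $S_1$ to the product of the two groups $\gen{x_i}N_i/\gen{v_i}N_i$. Both of its components are onto, so its image contains the diagonal element. That element is the image of $y$, since $x_2\in\gen{v_1}N_1$ and $x_1\in\gen{v_2}N_2$ by Lemma \ref{l:S1}(c). A further conjugation in $\gen{x_1,x_2}$ gives $t'$.

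Since $M\cap N_1\cap N_2=1$, we have $[t,t']=w$. A morphism in $\F_w$ sending $\gen{t,w}$ to $\gen{v_1,v_2}$ therefore sends $t'$ to a swapper. So swappers exist in all cases. If $\sigma$ is one, then $[x_1,\sigma]\in M$, so $y\in M$ and $t'=ty$. Also, if a swapper $\sigma$ inverts $y$, then $\sigma^{x_1}=\sigma y$.

Let $\caly$ be the $\F_w$-conjugacy class of $y$; it contains $y^{\pm1}$ and $y'^{\pm1}$. The normalizer of $\gen y$ has index $2$ in $S_w$. No conjugate of $\gen y$ is normal in $S_w$, since it would centralize $\Delta_1$, while $w\notin\Phi(C_1)$. So $\gen y$ is fully normalized in $\F_w$. Therefore
\begin{equation}\label{e:ty}
\text{if $t\in\cali_w$ inverts $y^*\in\caly$, then $ty^*\in\cali_w$.}
\end{equation}

\step{Step 3: $\caly\cap S_1=\{y^{\pm1},y'^{\pm1}\}$.} Let $y^*\in\caly$ centralize $x_1$ and $x_2$. Then $y^*=yc$, where $c^2=1$ and $c$ centralizes $\Delta_1\Delta_2$. An inverter $t\in\Delta_1\Delta_2$ inverts both $y$ and $y^*$. So $ty\gen{v_1,v_2,c}\subseteq\cali$ by \eqref{e:ty}, and $c\in\gen{v_1,v_2}$ by Lemma \ref{l:width}(b). Thus $y^*\in\{y^{\pm1},y'^{\pm1}\}$.

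Next, let $t\in\cali_w$ commute with some $y^*\in\caly$. We claim that $\gen{t,y^*}$ is $\F_w$-conjugate to $P_0=\gen{v_1,y}\nsg S_w$. We can assume that $y^*=y$ and that $t$ is a swapper. Then $y=x_1x_1^t$ is a product of two inverters $dd^t$ which commute with $t$. A morphism in $\F_w$ sending $t$ to $v_1$ sends these to inverters. So it sends $y$ to an element centralizing $x_1$ and $x_2$, and the claim follows. We deduce that, for such $t$ and $y^*$,
\begin{equation}\label{e:noQ}
\text{no $\F$-conjugate $x^*\in S_w$ of $x$ satisfies $x^{*2}=t=[y^*,x^*]$.}
\end{equation}
Indeed, $x^*$ would normalize $\gen{t,y^*}$, so we could assume that this group is $P_0$ and that $t=v_i$. Then $x^*$ would invert $x_i$, and $\gen{x_i,x^*}\cong Q_8$.

By \eqref{e:noQ}, no element of $\caly\cap S_1$ inverts $x_1$ or $x_2$. This finishes Step 3.

\step{Step 4: The quaternion groups.} Some swapper inverts $y$. Moving it to $v_1$ shows that $\caly\nsubseteq S_1$. Each $a\in\caly\sm S_1$ inverts exactly one of $y$ and $y'$, and $v_1a$ is a swapper by \eqref{e:ty}. Let $L_1$ be generated by those $a$ which invert $y$, and $L_2$ by those which invert $y'$. Then $\{L_1,L_2\}$ is an $S_w$-conjugacy class.

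Let $a,b\in\caly\sm S_1$ both invert $y$. The $A_1$-conjugates of $a$ form the coset $a[A_1,a]$, where $[A_1,a]$ is cyclic of order $|A|$, contains $y$, and is inverted by $a$. The element $c=a^{-1}b$ centralizes $x_1$ and $x_2$, and is inverted by $a$.

Suppose $c\in\Delta R$. We claim that $b\in a[A_1,a]$. After replacing $a$ by an $A_1$-conjugate, $c\in\gen v\times R$, and $w$ is not a square in this group. If $c\notin\gen w$, then $\gen c$ contains an involution $c_0\ne w$. It centralizes $a$ and $\Delta_1\Delta_2$. Also $ac_0\in\caly$, since $\gen{a,b}/\gen w$ is dihedral. So $\sigma=v_1a$ and $\sigma c_0$ are swappers, and $\sigma\gen{V_{1,\sigma},c_0}\subseteq\cali$. This contradicts Lemma \ref{l:width}(b), and proves the claim.

Suppose $c\notin\Delta R$. The claim, applied to $a^c=ac^2$, gives $c^2\in[A_1,a]$. Since $c$ centralizes $x$ and $[u,c]$ generates $A$, the element $[u,c^2]$ generates $\Phi(A)$. So $\gen{c^2}=[A_1,a]$, and likewise $\gen{c^2}=[A_1,b]$. As $|S_1:\Delta R|=2$, the claim now shows that $L_1=\gen{a,c}$.

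In all cases, $L_1$ and $L_2$ are generalized quaternion, $L_1\cap L_2=\gen w$, and $\caly$ is the set of elements of order $4$ in $L_1\cup L_2$. The two groups normalize each other. If generators $a\in L_1\sm S_1$ and $b\in L_2\sm S_1$ did not commute, then $b$ would invert $a$. Moving $a$ to $y$ would then show that $ab\in\caly$. But $ab\in S_1$ inverts $y$, contrary to Step 3. Thus $[L_1,L_2]=1$, and Lemma \ref{l:packet} applies.

\step{Step 5: Axiom (Q3).} Each involution in $L_1L_2\sm\{w\}$ is $\F_w$-conjugate to $yb$ for some $b\in\caly\cap L_2$. This is $v_1$ or $v_2$ if $b\in S_1$. Otherwise it is the product of $yv_1\in\gen{y'}$ with the swapper $v_1b$. So by \eqref{e:ty}, all of these involutions lie in $\cali_w$.

Let $a^*\in S_w$ be $\F$-conjugate into $L_1\sm\gen w$, and suppose that it exchanges $L_1$ and $L_2$. The involution $\zeta\in\gen{a^*}$ is not $w$, by Lemma \ref{l:packet}. Choose $\varphi\in\Hom_\F(C_S(\zeta),S_w)$ with $\zeta^\varphi=w$ and $a=(a^*)^\varphi\in L_1$. Note that $v_1\in C_S(\zeta)$.

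If $a^*\notin S_1$, then $w^\varphi=[a,v_1^\varphi]$ is an involution in $L_1L_2\sm\{w\}$. This is impossible, since $w\notin\cali$. If $a^*\in S_1$, it inverts just one of $x_1$ and $x_2$, say $x_1$. Then $x_1\in C_S(\zeta)$, and $t=v_1^\varphi=[a,x_1^\varphi]$ lies in $L_1L_2\sm\{w\}$, hence in $\cali_w$. Also $t$ commutes with $a$, and the conjugate $at$ of $a$ lies in $L_2$. So $a^2=w$ and $a\in\caly$, contrary to \eqref{e:noQ}.
\end{proof}

\begin{Thm}\label{t:two}
If $\F$ is simple and $q=2$, then $\F$ is of odd Lie type.
\end{Thm}

\begin{proof}
By Proposition \ref{p:narrow}, we can assume that $\cali$ has an element of width $2$. Then Proposition \ref{p:linear} or \ref{p:orth} gives a quaternion fusion packet. Apply Theorem \ref{t:known}(a) and the last statement in Lemma \ref{l:N}.
\end{proof}

\appendix
\section{Background results on groups and modules}

An \emph{offender} on a faithful $\mathbb F_2[G]$-module $Y$ is an elementary abelian $2$-subgroup $A\ne1$ of $G$ with $|A|\ge|Y:C_Y(A)|$. It is an \emph{over-offender} if the inequality is strict.

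\begin{Thm}[\cite{BHS,MS}]\label{t:FF}
Let $G$ be a finite group with $O_2(G)=1$, in which a Sylow $2$-subgroup $T$ lies in a unique maximal subgroup. Let $Y$ be a faithful $\mathbb F_2[G]$-module with an offender. Then there are no over-offenders. The offenders generate a subgroup $E_1\times\dots\times E_r$ whose factors are permuted transitively by $T$, and $[Y,E_i,E_l]=1$ for $i\ne l$. Each offender is a product of offenders in the factors. One of the following holds.
\begin{enuma}
\item $E_i\cong\SL_2(2^n)$, the module $[Y,E_i]/C_{[Y,E_i]}(E_i)$ is natural, and the offenders in $E_i$ are its Sylow $2$-subgroups.
\item $E_i\cong\Sigma_{2^n+1}$ with $n\ge2$, $[Y,E_i]$ is the natural module of dimension $2^n$, and the offenders in $E_i$ are generated by transpositions.
\end{enuma}
\end{Thm}

\begin{Thm}[\cite{Ba,Ni,St}]\label{t:push}
Let $L$ be a finite group such that the Frattini quotient of $L/O_2(L)$ is $\SL_2(2^n)$. Assume that no nontrivial characteristic subgroup of a Sylow $2$-subgroup is normal in $L$. Then $O^2(L)$ acts nontrivially on at most one factor of an $L$-chief series of $O_2(L)$.
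\end{Thm}

\begin{Lem}\label{l:module}
Let $q=2^n$, and let $U$ be a Sylow $2$-subgroup of $E=\SL_2(q)$. Let $V=[V,E]$ be an $\mathbb F_2[E]$-module such that $V/C_V(E)$ is natural.
\begin{enuma}
\item For $b\in U^\#$, the subgroup $C_V(b)=C_V(U)=[V,U]$ has index $q$ in $V$.
\item If $q\ge4$, then $V$ is a quotient of the module of symmetric $2\times2$ matrices over $\mathbb F_q$. In suitable coordinates on that module, $b\in U\cong\mathbb F_q$ acts by $(a,c,d)\mapsto(a,c+ab,d+ab^2)$, and the vectors fixed by $E$ are those with $a=d=0$.
\item If additive bijections $\alpha,\beta,\gamma$ of $\mathbb F_q$ satisfy $\alpha(a)\beta(b)=\gamma(ab)$, they are scalar multiples of a single field automorphism.
\end{enuma}
\end{Lem}

\begin{proof}
In (a), $[V,b]C_V(E)$ has index $q$ and is centralized by $b$, and $C_V(E)\le[V,U]$ by Gasch\"utz's theorem. Point (b) is the standard fact that the first cohomology of the natural module has dimension $1$ over $\mathbb F_q$. In (c), set $a=1$ or $b=1$ to see that $\alpha/\alpha(1)=\beta/\beta(1)=\gamma/\gamma(1)$, and that this map is multiplicative.
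\end{proof}

\begin{thebibliography}{BGLB}

\bibitem[AOV]{AOV} K. Andersen, B. Oliver, and J. Ventura, \emph{Reduced fusion systems over $2$-groups of small order}, J. Algebra 489 (2017); arXiv:1606.05059.

\bibitem[A1]{A1} M. Aschbacher, \emph{A factorization theorem for $2$-constrained groups}, Proc. London Math. Soc. 43 (1981).

\bibitem[A2]{A2} M. Aschbacher, \emph{Generation of fusion systems of characteristic $2$-type}, Invent. Math. 180 (2010).

\bibitem[A3]{A3} M. Aschbacher, \emph{Quaternion fusion packets}, Contemp. Math. 765, Amer. Math. Soc., 2021.

\bibitem[AKO]{AKO} M. Aschbacher, R. Kessar, and B. Oliver, \emph{Fusion systems in algebra and topology}, Cambridge Univ. Press, 2011.

\bibitem[Ba]{Ba} B. Baumann, \emph{\"Uber endliche Gruppen mit einer zu $L_2(2^n)$ isomorphen Faktorgruppe}, Proc. Amer. Math. Soc. 74 (1979).

\bibitem[vB]{vB} M. van Beek, \emph{Fusion systems and simple groups with class two Sylow $p$-subgroups}, arXiv:2409.18870.

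\bibitem[BLO]{BLO} C. Broto, R. Levi, and B. Oliver, \emph{The homotopy theory of fusion systems}, J. Amer. Math. Soc. 16 (2003).

\bibitem[BHS]{BHS} D. Bundy, N. Hebbinghaus, and B. Stellmacher, \emph{The local $C(G,T)$ theorem}, J. Algebra 300 (2006).

\bibitem[BGLB]{BGLB} D. Burrell, P. Gautam, J. Lynd, and M. van Beek, \emph{Fusion systems on groups of order $2^{10}$}, arXiv:2612.12978.

\bibitem[Ch]{Ch} A. Chermak, \emph{Fusion systems and localities}, Acta Math. 211 (2013).

\bibitem[CH]{CH} A. Chermak and E. Henke, \emph{Fusion systems and localities -- a dictionary}, Adv. Math. 410 (2022).

\bibitem[He]{He} E. Henke, \emph{Minimal fusion systems with a unique maximal parabolic}, J. Algebra 333 (2011); arXiv:1007.2159.

\bibitem[HL]{HL} E. Henke and J. Lynd, \emph{Fusion systems with Benson--Solomon components}, Duke Math. J. 171 (2022); arXiv:1806.01938.

\bibitem[LO]{LO} R. Levi and B. Oliver, \emph{Construction of $2$-local finite groups of a type studied by Solomon and Benson}, Geom. Topol. 6 (2002); correction, ibid. 9 (2005).

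\bibitem[MS]{MS} U. Meierfrankenfeld and B. Stellmacher, \emph{The general FF-module theorem}, J. Algebra 351 (2012).

\bibitem[Ni]{Ni} R. Niles, \emph{Pushing-up in finite groups}, J. Algebra 57 (1979).

\bibitem[O1]{O1} B. Oliver, \emph{Simple fusion systems over $p$-groups with abelian subgroup of index $p$: I}, J. Algebra 398 (2014).

\bibitem[O2]{O2} B. Oliver, \emph{Reduced fusion systems over $2$-groups of sectional rank at most $4$}, Mem. Amer. Math. Soc. 239 (2016).

\bibitem[St]{St} B. Stellmacher, \emph{Pushing up}, Arch. Math. 46 (1986).

\end{thebibliography}

\end{document}
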